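\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{thmB}{Theorem~B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\epsilon{\varepsilon}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
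\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\fpt}{fpt}
\DeclareMathOperator{\lct}{lct}

\title[Log Fano varieties in large characteristic]{Boundedness and $F$-regularity of log Fano varieties\\ in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Borisov--Alexeev--Borisov conjecture predicts that $\epsilon$-log canonical log Fano varieties of a given dimension form a bounded family. We prove it in every dimension when the characteristic is large in terms of the dimension and $\epsilon$. We also show that these varieties are globally $F$-regular and that their divisorial algebras are finitely generated. Cones over them are therefore strongly $F$-regular, with Noetherian anti-canonical cover.
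\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a normal variety over an algebraically closed field, and $\Delta$ an effective $\Q$-divisor with $K_X+\Delta$ $\Q$-Cartier. The pair $(X,\Delta)$ is \emph{$\epsilon$-lc} if every prime divisor on every normal birational model of $X$ has log discrepancy at least $\epsilon$. Positivity of log discrepancies is closely tied to strong $F$-regularity: a $\Q$-Gorenstein strongly $F$-regular ring is log terminal \cite{HW}, and a fixed log terminal singularity of characteristic zero has strongly $F$-regular reductions modulo all large primes \cite{Ha,MS}.

The second statement says nothing about a singularity that is given in characteristic $p$. For that, one needs a bound on $p$ in terms of the dimension and $\epsilon$ alone. In the graded case this is a question about Fano varieties, and it leads to the following conjecture.

\begin{conj}[Borisov--Alexeev--Borisov]
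\label{conj:BAB}
Fix $n\ge1$ and $\epsilon>0$. The projective varieties $X$ of dimension $n$ that carry an $\epsilon$-lc pair $(X,\Delta)$ with $-(K_X+\Delta)$ nef and big form a bounded family.
\end{conj}

In characteristic zero this is a theorem of Birkar \cite{Bi1,Bi2}. We prove it in all large characteristics:

\begin{thmA}[Corollary~\ref{cor:main}]
Given $n\ge1$ and $\epsilon>0$, there is an integer $N=N(n,\epsilon)$ with the following property. Let $(X,\Delta)$ be a projective $\epsilon$-lc pair of dimension $n$ over an algebraically closed field of characteristic $p>N$, with $-(K_X+\Delta)$ nef and big. Then:
\begin{enumerate}[\quad\rm(1)]
\item $X$ embeds in $\PP^N$ with degree at most $N$, and $\vol(-K_X)\le N$.
\item For some $m\le N$, the system $|-mK_X|$ is birational and has a member $D$ such that $(X,\frac1mD)$ is klt.
\item $X$ is globally $F$-regular, and lifts to the ring of Witt vectors.
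\item For any Weil divisors $D_1,\dots,D_r$, the ring $\bigoplus_{a\in\N^r}H^0(X,\sum a_jD_j)$ is finitely generated.
\end{enumerate}
\end{thmA}

No bound on Cartier indices or on the coefficients of $\Delta$ is assumed. Earlier results on Conjecture~\ref{conj:BAB} in positive characteristic include the following cases:
\begin{enumerate}[\quad\rm(1)]
\item toric Fano varieties \cite{BB},
\item surfaces \cite{Al}, see also \cite{CTW1},
\item threefolds in large characteristic, by recent work of Liu \cite{Liu} and Jiang \cite{Ji}.
\end{enumerate}
The argument in \cite{Ji} rests on the three-dimensional minimal model program, and gives boundedness above a characteristic that does not depend on $\epsilon$. Our bound $N$ does depend on $\epsilon$, it is not effective, and we prove nothing for $p\le N$. For global $F$-regularity, the dependence on $\epsilon$ is necessary by \cite{CTW2}, and the dependence on $n$ by \cite{To}.

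Singh, Takagi, and Varbaro \cite{STV} showed that a standard graded strongly $F$-regular ring $(R,\m)$ with Noetherian anti-canonical cover is Gorenstein precisely when $\fpt(\m)=-a(R)$. Pande \cite{Pa} later removed the assumption on the cover. Theorem~A derives both hypotheses of \cite{STV} from a condition on discrepancies:

\begin{thmB}[Corollary~\ref{cor:graded}]
Let $(R,\m)$ be a normal standard graded ring of dimension $n+1$ over an algebraically closed field of characteristic $p>N(n,\epsilon)$.
\begin{enumerate}[\quad\rm(1)]
\item If $\Proj R$ carries a pair as in Theorem~A, then $R$ is strongly $F$-regular and its anti-canonical cover is Noetherian.
\item This applies if $R$ is $\Q$-Gorenstein, log terminal, and $\epsilon$-lc away from $\m$. In that case $\fpt(\m)=\lct(\m)$, and $R$ is Gorenstein if and only if $\lct(\m)=-a(R)$.
\end{enumerate}
\end{thmB}

In particular, a standard graded isolated log terminal singularity is strongly $F$-regular once $p$ exceeds a bound that depends only on its dimension.

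We now describe the proof. Resolution of singularities, Kodaira-type vanishing, and the minimal model program are not available on $X$. We use instead the stability of the anti-canonical ring under the trace of Frobenius. Let $T$ be the least degree in which the anti-canonical map is generically finite and separable. In Section~\ref{sec:I} we cover $X$ by subvarieties $G$ that have bounded degree under an anti-canonical map of degree comparable to $T$. They are chosen so that the restricted ring is still stable under the trace, up to a small error. These subvarieties replace the non-klt centers of \cite{HMX,Bi1}. Since $G$ is bounded and $p$ is large, the theorems of characteristic zero apply to $G$. In Section~\ref{sec:II} we use the trace to move a base point free system on a resolution of $G$, first to a lower degree and then to a higher order of vanishing at a point of $X$. The first move bounds $T$, and the second shows that $G$ is birational to $X$.

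Between the two moves we need a lower bound for log canonical thresholds in characteristic zero. Birkar's bound \cite{Bi2} concerns effective boundaries, while ours have negative coefficients. The required statement is Theorem~\ref{thm:lct}, whose proof is independent of the other sections.

Several ingredients have antecedents. Lemma~\ref{lem:gauge} is a form of gauge boundedness \cite{Bl}. Producing sections from jets by the trace is due to Musta\c t\u a and Schwede \cite{MuS}. Differentiation in the parameter direction comes from \cite{EKL}, and the separation of scales is suggested by the successive minima of \cite{AI}. Global generation of Frobenius pushforwards is used as in \cite{Ke,Pat}. The rounding argument in Lemma~\ref{lem:support} is modeled on Shokurov's saturation \cite{Sho}. The use of ultraproducts follows \cite{Sch}.

\medskip

Varieties are geometrically integral, and $k$ denotes an algebraically closed field. A projective variety is of \emph{Fano type} if it carries a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample. We write $D=D^+-D^-$ for the decomposition of a divisor into its positive and negative parts. A \emph{sub-pair} is a pair whose boundary may have negative coefficients. We assume, as we may, that $\epsilon\le1/2$.

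\section{Preliminaries on traces and ultraproducts}
\label{sec:prelim}

Let $F$ be a function field of transcendence degree $n$ over $k$, and put $\omega_F=\bigwedge^n\Omega_{F/k}$. We call an element of $\omega_F^{-m}$ a \emph{form of degree $m$}. On a normal model $Y$ of $F$, a nonzero form $s$ of degree $m>0$ is a rational section of $\sO_Y(-mK_Y)$, and we set $B_s=\frac1m\dv(s)$. The log discrepancy $A_s(E)$ of a prime divisor $E$ over $Y$, with respect to $(Y,B_s)$, does not depend on $Y$. For spaces of forms $U$ and $V$, we write $UV$ and $V^r$ for the spans of products. A space of forms of one degree is \emph{birational} if its ratios generate $F$.

For a normal projective variety $X$, we view $\sR(X)=\bigoplus_{m\ge0}H^0(X,-mK_X)$ as an algebra of forms. If $-K_X$ is big, that is, $\Q$-linearly equivalent to the sum of an ample and an effective $\Q$-divisor, then $\sR(X)_m$ is birational for all $m\gg0$.

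\begin{defn}[cf.~\cite{CP}]
A normal projective variety $X$ is \emph{potentially $\epsilon$-Fano} if $-K_X$ is big and $\sup_sA_s(E)\ge\epsilon$ for each prime divisor $E$ over $X$. Here $s$ runs over the nonzero forms of positive degree in $\sR(X)$.
\end{defn}

\begin{lem}
\label{lem:basic}
\begin{enumerate}[\quad\rm(1)]
\item If $(X,\Delta)$ is a projective $\epsilon$-lc pair with $-(K_X+\Delta)$ nef and big, then $X$ is potentially $\epsilon$-Fano.
\item Let $F'/F$ be finite and separable, and let $E'$ be a prime divisor of $F'$ lying over $E$ with ramification index $e$. Then $A_s(E')\ge eA_s(E)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $-(K_X+\Delta)\sim_\Q A_j+\frac1jD$, with $D$ effective and fixed, and $A_j$ ample. Given $E$, choose $A_j$ effective and not containing the center of $E$. Then $\Delta+A_j+\frac1jD$ is of the form $B_s$, and we let $j\to\infty$.

(2) A top form with at most a simple pole along $E$ has at most a simple pole along $E'$. Write $s$ in terms of a form with exactly a simple pole along $E$.
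\end{proof}

Suppose $k$ has characteristic $p>0$, and let $q=p^e$. The Cartier operator induces the \emph{trace} $\Tr_q\colon\omega_F^{-(qm+q-1)}\to\omega_F^{-m}$. If $z_1,\dots,z_n$ is a separating transcendence basis and $\partial=(dz_1\wedge\dots\wedge dz_n)^{-1}$, then
\[
\Tr_q\Big(\sum_{\alpha\in[0,q)^n}f_\alpha^qz^\alpha\partial^{qm+q-1}\Big)=f_{(q-1,\dots,q-1)}\partial^m.
\]
We use the following standard facts; see \cite[\S1.3]{BK}. One has $\Tr_q(t^qs)=t\Tr_q(s)$ for each form $t$, and the trace is compatible with finite separable extensions. At a regular point of a model, after trivializing the canonical sheaf, the trace generates $\mathrm{Hom}(F^e_*\sO,\sO)$ as an $F^e_*\sO$-module. In particular, $\Tr_q$ preserves $\sR(X)$. If $s$ vanishes to order $\nu$ at a smooth closed point, then $\Tr_q(s)$ vanishes there to order at least $\nu/q-n$.

The symbol $O(1)$ denotes a number, or a divisor with fixed support, that stays bounded as a power $Q$ of $p$ tends to infinity, all other data being fixed.

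\begin{lem}
\label{lem:smooth}
Let $W$ be a smooth projective variety of dimension $d\ge1$ over a field of characteristic $p$. Let $H$ be very ample, and put $\deg D=D\cdot H^{d-1}$. Let $\eta$ be an effective $\R$-divisor.
\begin{enumerate}[\quad\rm(1)]
\item The divisor $(\deg\eta)H-\eta$ is nef.
\item Let $\Sigma$ be a reduced simple normal crossing divisor, and suppose that $\deg\eta<\delta\le1$. Let $D_Q$ be effective integral divisors with $D_Q\le Q((1-\delta)\Sigma+\eta)+O(1)$. For $Q\gg0$ and every closed point $w$, the equation of $D_Q$ at $w$ is not in $\m_w^{[Q]}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that the field is algebraically closed and $\eta$ is prime. Given $w\in W$, let $\pi\colon W\to\PP^d$ be a general linear projection. Then $\pi^*\pi_*\eta-\eta$ is an effective divisor in the given class that misses $w$.

(2) We have $D_Q\le\lceil(1-\delta)Q\rceil\Sigma+\eta_Q$, with $\eta_Q$ effective, integral, and of degree less than $\delta Q-1$. The multiplicity of $\eta_Q$ at $w$ is at most its degree. So, in coordinates adapted to $\Sigma$, the initial form of the equation of the right side has all exponents less than $Q$.
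\end{proof}

Next we set up the passage to characteristic zero. Fix a nonprincipal ultrafilter on $\N$. From here to Theorem~\ref{thm:bounded}, every object depends on an index $i\in\N$, which we suppress. Each assertion is meant to hold for all $i$ in some member of the ultrafilter. A \emph{constant} is a number independent of $i$. We write $a\lesssim b$ if $a\le\gamma b$ for a constant $\gamma$. A number $a$ is \emph{bounded} if $|a|\lesssim1$, and \emph{infinitesimal} if $|a|$ is less than each positive constant. A bounded integer is a constant, and the reciprocal of an unbounded number is infinitesimal.

Let $\kappa$ be a field of unbounded characteristic. Its ultraproduct $\kappa^*$ has characteristic zero, and is algebraically closed if $\kappa$ is. A finite diagram of projective schemes and coherent sheaves over $\kappa^*$ is defined over a finitely generated $\Z$-algebra $\sA\subset\kappa^*$, and this inclusion is induced by homomorphisms $\sA\to\kappa$. Base change gives a diagram over $\kappa$. We call the objects that arise in this way \emph{bounded}, and write $W^*$ for the object from which $W$ arises.

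Any nonzero element of $\sA$ may be inverted. Hence constructible properties, such as smoothness, normal crossings, ampleness, and birationality, hold for $W^*$ if and only if they hold for $W$. By the finiteness of Hilbert schemes, a projective variety of bounded dimension and degree is bounded. So is an effective integral divisor of bounded degree on a smooth bounded variety, and so is any space of sections of a bounded line bundle.

\begin{lem}
\label{lem:transfer}
Let $X$ be a bounded variety over $k$, of unbounded characteristic, such that $X^*$ is of Fano type.
\begin{enumerate}[\quad\rm(1)]
\item Let $X\dashrightarrow X'$ be a birational contraction, that is, a birational map whose inverse contracts no divisor, with $X'$ normal and projective. Then $X'$ is bounded, and arises from a variety of Fano type.
\item Assertions {\rm(3)} and {\rm(4)} of Theorem~A hold for $X$.
\end{enumerate}
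\end{lem}

\begin{proof}
Let $Y^*\to X^*$ be a small $\Q$-factorialization, and $W^*\to Y^*$ a resolution. Since $H^1(\sO_{W^*})=H^2(\sO_{W^*})=0$, we have $b_1(W^*)=0$ and $b_2(W^*)=\rho(W^*)$. By smooth proper base change, $W$ has the same Betti numbers. The injection $\Pic(W^*)_\Q\to\Pic(W)_\Q$ is therefore bijective. It follows that $Y$ is $\Q$-factorial, with the same rational class group as $Y^*$.

By \cite[Corollary~1.3.2]{BCHM}, $Y^*$ is a Mori dream space. By \cite[Proposition~1.11]{HK}, its effective cone is a finite union of rational polyhedral cones. Each of these is generated by the exceptional divisors of a birational contraction of $Y^*$, together with the pullbacks of finitely many semiample divisors on its target. These finitely many data pass to $Y$. So the ample model on $Y$ of a rational class in one of the cones arises from its ample model on $Y^*$, and belongs to a finite list. In particular, rational classes on the boundary of the effective cone of $Y^*$ are not big on $Y$. By convexity, the effective cones of $Y$ and $Y^*$ agree.

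Thus $Y$ is a Mori dream space with the same chambers, which gives assertion (4). The variety $X'$ is the ample model of a big class on $Y$, and birational contractions of $Y^*$ are of Fano type. This proves (1).

Now spread out a klt log Fano pair $(X^*,\Delta^*)$ over $\sA$. We may assume that $\sA$ is smooth over $\Z$, so that $\sA\to k$ lifts to the Witt vectors. We may also assume that the Cartier index $r$ of $K_{X^*}+\Delta^*$ is invertible and, by \cite[Theorem~1.2]{SS}, that the closed fibers of the pair are globally $F$-regular. Let $D$ be an ample effective relative Cartier divisor containing $\Supp\Delta$ and the non-smooth locus. By \cite[Theorem~3.9]{SS}, a geometric fiber is globally $F$-regular if the trace
\[
H^0((1-q)(K+\Delta)-D)\longrightarrow H^0(\sO)
\]
is nonzero for some $q=p^e\equiv1\bmod r$. On a closed fiber this holds for arbitrarily large $q$. By Serre vanishing, a section with nonzero trace then extends to the nearby fibers of the same characteristic. Hence all geometric fibers of positive characteristic are globally $F$-regular.
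\end{proof}

\section{Positive characteristic case I: bounded subvarieties}
\label{sec:I}

In this section $k$ has unbounded characteristic $p$, and $X$ is a normal projective variety of constant dimension $n\ge1$ with $-K_X$ big. Its singularities play no role. Put $K=k(X)$ and $\sR=\sR(X)$. Let $T$ be the least positive integer for which $\sR_T$ contains forms $x_0,\dots,x_n$ such that the ratios $z_j=x_j/x_0$ form a separating transcendence basis of $K$. Set
\[
T'=(2n+1)T-1,\qquad V=\sR_{T'},\qquad\partial=(dz_1\wedge\dots\wedge dz_n)^{-1}.
\]

\begin{lem}
\label{lem:gauge}
For each power $q$ of $p$, one has $\sR_{qT-1}\subseteq x_0^{-2nq}\partial^{q-1}V^q$. In particular, $V$ is birational.
\end{lem}

\begin{proof}
Let $s=\sum f_\alpha^qz^\alpha\partial^{qT-1}$ lie in $\sR_{qT-1}$, and write $\alpha'=(q-1,\dots,q-1)-\alpha$. Both $x_0^{nq}z^\alpha$ and $x_0^{nq}z^{\alpha'}$ are monomials of degree $nq$ in the $x_j$. Hence
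\[
s_\alpha:=\Tr_q(x_0^{nq}z^{\alpha'}s)=x_0^nf_\alpha\partial^{T-1}
\]
lies in $\sR_{(n+1)T-1}$, and $x_0^{2nq}\partial^{1-q}s=\sum_\alpha(x_0^{nq}z^\alpha)s_\alpha^q$ lies in $V^q$. The last assertion follows because $\sR_{qT-1}$ is birational for $q\gg0$.
\end{proof}

Let $X'\subseteq\PP(V)$ be the image of $X$, and let $x\in X'(K)$ be its generic point. The degree of $X'$ need not be bounded. Nevertheless, curves of small degree relative to their multiplicity at $x$ lie in subvarieties of bounded degree.

\begin{lem}
\label{lem:hull}
There are a constant $\gamma$ and closed subsets $Z_0\subseteq Z_1\subseteq\cdots$ of $X'_K$, nonempty and with every component containing $x$, such that:
\begin{enumerate}[\quad\rm(1)]
\item The degrees of the components of $Z_j$ are bounded in terms of $n$ and $j$.
\item Every integral curve $C\subseteq X'_{\overline K}$ through $x$ with $\gamma\deg C\le j\mult_xC$ lies in $(Z_j)_{\overline K}$.
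\end{enumerate}
\end{lem}

\begin{proof}
Choose $V_0\subseteq V$ of dimension $n+1$ such that $k[V]$ is finite over $k[V_0]$. For $q\gg0$, the pigeonhole principle gives $V^{(n+2)q}=V_0^{[q]}V^{(n+1)q}$. Multiplying a nonzero element of $\sR_{qT-1}$ by a suitable monomial of degree $nq$ in the $x_j$, we obtain a form $h\in\sR$ with $\Tr_q(h)\ne0$. Put $U=\Tr_q(hV^{(n+1)q})$. This is a nonzero subspace of $\sR_{T''}$ with $T''\lesssim T$, and
\begin{equation}
\label{eq:VU}
VU\subseteq\Tr_q(hV^{(n+2)q})=V_0U.
\end{equation}

Let $\mathcal Z\subseteq\PP(V)\times\PP(U)$ be defined by the kernel of $V\otimes U\to VU$. By \eqref{eq:VU}, the elements of $V_0$ have no common zero on $\mathcal Z$. So the image of $\mathcal Z$ in $\PP(V)$ has dimension at most $n$. It contains $X'$, which is therefore one of its components, and the only one through $x$.

Intersect $\mathcal Z_K$ with the zero loci of all elements of $K\otimes V$ and $K\otimes U$ that vanish to order greater than $j$ at $x$. The result is a linear section of a Segre variety $\PP^a\times\PP^b$ with $a,b<\binom{n+j}{n}$. Let $Z_j$ be the union of the components through $x$ of its image in $\PP(V)_K$. Then $Z_j\subseteq X'_K$, and (1) follows from B\'ezout's inequality.

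For (2), take a large power $q$ of $p$, put $a=\lfloor qT/2T''\rfloor$, and choose a nonzero $h'\in\sR_{qT-1-aT''}$. Lemma~\ref{lem:gauge} gives $h'U^a\subseteq x_0^{-2nq}\partial^{q-1}V^q$. The forms $h'$, $x_0$, and $\partial$ have no zero or pole at $x$. Hence, on the normalization of $C$, the moving part of $U$ has degree at most $(q/a)\deg C$. Choose a constant $\gamma\ge\max\{1,q/a\}$. If $\gamma\deg C\le j\mult_xC$, then all the elements used to define $Z_j$ vanish on $C$.
\end{proof}

We now prove the main statement of this section. Condition (2) below is the substitute for adjunction.

\begin{thm}
\label{thm:cover}
There are a finite separable extension $F/K$ and a field $k\subseteq\kappa\subseteq F$, with $F/\kappa$ a regular extension of transcendence degree $d$, such that:
\begin{enumerate}[\quad\rm(1)]
\item The closure $G$ of the image of $\Spec F$ in $\PP(V)_\kappa$ has bounded degree and function field $F$.
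\item There are a power $q>1$ of $p$ and a nonzero $g\in\omega_F^{-l}$ such that $g\kappa\subseteq\kappa^q\sR_l$. The number $\tau=l/(q-1)$ is nonnegative, and $\tau/T$ is infinitesimal.
\item If $d=n$, then $F=K$ and $\kappa=k$. If $d<n$, then for each smooth closed point $\xi\in X$ there is a nonzero form $f\in\sR$ with $T\ord_\xi(f)/\deg f$ unbounded.
\item If $T$ is unbounded, then $d>0$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Construction of $F$ and $\kappa$.} Let $d$ be the maximum of $\dim Z_j$ over constant $j$, attained at $j_0$. The largest $j_1\le i$ with $\dim Z_{j_1}=d$ is then unbounded. Choose a $d$-dimensional component of $Z_{j_0}$, and let $Z\subseteq X'\times X'$ be its closure, so that the component is the generic fiber of the first projection. The variety $Z$ contains the diagonal, with bounded multiplicity.

Both projections $Z\to X'$ are separable. Indeed, each generic fiber is an integral $K$-scheme with a rational point of multiplicity less than $p$. This multiplicity does not change on extending scalars to $\overline K$. If the function field were inseparable over $K$, every component of the geometric fiber would have multiplicity divisible by $p$, and so would the point.

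Put $c=n-d$. At a general closed point of $Z$, both projections are smooth. Restrict the family to a general smooth $c$-dimensional locally closed subvariety of the first factor, passing through the image of this point. The second projection of the restricted family is \'etale at the point. Let $F$ be the function field of the restricted family there, and let $\kappa$ be the algebraic closure in $F$ of the function field of the base. This gives (1). If $c=0$, then $F=K$ and $\kappa=k$, and we take $g=1$. Assume from now on that $c>0$.

\emph{Jets on a transversal slice.} Let $t_1,\dots,t_c$ be a separating transcendence basis of $\kappa/k$. Let $v_0,\dots,v_d\in V$ be general, and put $y_j=v_j/v_0$. The $y_j$ form a separating transcendence basis of $F/\kappa$. So $t'=t-t(x)$ and $y'=y-y(x)$ are formal coordinates on $X'_{\overline F}$ at $x$. Let $Y$ be the component through $x$ of the linear section $y'=0$. It has dimension $c$ and is smooth at $x$.

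Since the $v_j$ are general, $x$ is an isolated point of $Y\cap Z_{j_1}$. By Lemma~\ref{lem:hull}, the Seshadri constant of $\sO_Y(1)$ at $x$ is at least $j_1/\gamma$. Fix an unbounded integer $\lambda<j_1/\gamma$. By Serre vanishing, on $\PP(V)$ and on the blow-up of $Y$ at $x$, the space $V^r$ generates the jets of order less than $\lambda r$ on $Y$ at $x$ for $r\gg0$. Now multiply by the monomials of degree at most $r$ in $y'$. We find that the image of $\overline F\otimes V^{2r}$ in $\overline F[[t',y']]/(t')^{\lambda r}$, after division by $v_0^{2r}$, has dimension at least
\begin{equation}
\label{eq:count}
\binom{r+d}{d}\binom{\lambda r+c-1}{c}.
\end{equation}

\emph{Proof of {\rm(3)} and {\rm(4)}.} By \eqref{eq:count}, we have $\lambda^cr^n\lesssim\dim V^{2r}$. So some nonzero $f\in V^{2r}$ has $\lambda^{c/n}r\lesssim\ord_\xi f$. This proves (3).

Suppose $d=0$, so that $Y=X'_{\overline F}$. Take a large power $q$ of $p$, and put $r=\lceil(n+1)q/\lambda\rceil$. Choose a nonzero form $h\in\sR$ with $q\le\deg h<2q$ and $\deg h+rT'=qm+q-1$ for an integer $m$. At a general closed point, $hV^r$ surjects onto $\sO/\m^{(n+1)q}$, hence onto $\sO/(\m^2)^{[q]}$. Therefore $\Tr_q(hV^r)\subseteq\sR_m$ surjects onto $\sO/\m^2$. By the definition of $T$, we get $T\le m\lesssim1+T/\lambda$, so $T$ is bounded.

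\emph{Proof of {\rm(2)}.} Let $\partial^{(\alpha)}$ be the Hasse derivatives of $\kappa$ with respect to $t$. Consider the homomorphism
\[
\iota\colon\kappa\otimes_kF\longrightarrow F[[u_1,\dots,u_c]],\qquad b\otimes s\longmapsto s\sum_\alpha\partial^{(\alpha)}(b)u^\alpha,
\]
and its extension to forms. It is the completion at the kernel $I$ of the multiplication map, with $u_j=t_j\otimes1-1\otimes t_j$. It carries $\partial^{(\alpha)}\otimes1$ to the Hasse derivative with respect to $u$. Order the monomials in $u$ by degree and then lexicographically, and let $\mathrm{in}(f)$ be the least exponent occurring in $\iota(f)$.

Taylor expansion of the second factor at $x$ maps $I$ into the ideal $(t')$. So the elements of order at least $\lambda r$ form a $\kappa$-subspace of $\kappa\otimes V^{2r}$ whose codimension is at least \eqref{eq:count}. On the other hand, for $f\in\kappa\otimes V^{2r}$, all coefficients of $\iota(f)$ lie in $\kappa V^{2r}$. The dimension of this space over $\kappa$ is asymptotic to $(\deg G)(2r)^d/d!$. Hence there is a constant $\delta>0$ such that, for $r\gg0$, at least $\delta(\lambda r)^c$ exponents $\alpha$ with $|\alpha|<\lambda r$ occur as $\mathrm{in}(f)$.

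Since $p$ is unbounded, we can choose such an $\alpha=\mathrm{in}(f)$ with every $\alpha_j$ prime to $p$ and at least $\delta\lambda r/4c$. Let $e_j$ be the $j$-th unit vector, and put $f_j=\partial^{(\alpha-\alpha_je_j)}f\in\kappa\otimes V^{2r}$. The relevant binomial coefficient is $1$, so $\mathrm{in}(f_j)=\alpha_je_j$. Choose a power $q>1$ of $p$ such that each $\alpha_j$ divides $q-1$, and set
\[
\varphi=\prod_jf_j^{(q-1)/\alpha_j}\in\kappa\otimes\sR_l,\qquad\text{where}\quad\frac{l}{q-1}=\sum_j\frac{2rT'}{\alpha_j}\lesssim\frac T\lambda.
\]
Then $\mathrm{in}(\varphi)=(q-1,\dots,q-1)$. Let $g$ be the corresponding coefficient. Every other monomial of $\iota(\varphi)$ has degree at least $c(q-1)$, so it is divisible by some $u_j^q$. Since $F[[u]]/(u_1^q,\dots,u_c^q)=\kappa\otimes_{\kappa^q}F$, the image of $\varphi$ in $\kappa\otimes_{\kappa^q}\omega_F^{-l}$ is
\[
g\prod_ju_j^{q-1}=\sum_{\beta\in[0,q)^c}t^{(q-1,\dots,q-1)-\beta}\otimes gt^\beta.
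\]
This image lies in $\kappa\otimes_{\kappa^q}(\kappa^q\sR_l)$. The $t^\beta$ form a basis of $\kappa$ over $\kappa^q$, so each $gt^\beta$ lies in $\kappa^q\sR_l$. This proves (2).
\end{proof}

\section{Positive characteristic case II: boundedness}
\label{sec:II}

We keep the notation of Section~\ref{sec:I}, and assume that $X$ is potentially $\epsilon$-Fano for a constant $\epsilon$. Let $\sS=\kappa\sR$, an algebra of forms of $F$. It contains $g$, and $\sS_m$ is birational for all $m\gg0$. We write $\tau B_g$ for $\dv(g)/(q-1)$, also when $\tau=0$.

The variety $G$ is bounded, so a resolution of $G^*$ gives a smooth bounded variety $W$ over $\kappa$ with a birational morphism to $G$. We are free to replace $W$ by a higher smooth bounded model. Degrees are taken with respect to a bounded very ample divisor $H$. The local rings of $W$ are local rings of smooth $k$-varieties, and $\bigwedge^n\Omega_{W/k}\cong\omega_{W/\kappa}$, so Section~\ref{sec:prelim} applies to $W$. If $d=0$, then $W=\Spec\kappa$, and all conditions on divisors below are vacuous.

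For a prime divisor $E$ over $W$, let $A_W(E)$ be its log discrepancy with respect to $(W,0)$, and put
\[
b_m(E)=\min_{0\ne s\in\sS_m}\ord_E(\dv_Ws),\qquad b(E)=\inf_m\frac{b_m(E)}m=\lim_m\frac{b_m(E)}m.
\]
By Lemma~\ref{lem:basic}~(2),
\begin{equation}
\label{eq:eps}
A_W(E)-b(E)\ge\epsilon.
\end{equation}
Set $\Lambda=\sum_Pb(P)P$, where $P$ runs over the prime divisors on $W$. Then $B_s\ge\Lambda$ for each nonzero form $s\in\sS$ of positive degree, and hence $b(E)\ge\ord_E\Lambda$.

\begin{lem}
\label{lem:degree}
$\Lambda$ is an $\R$-divisor, and $\deg(-K_W-\Lambda)\lesssim1/T$.
\end{lem}

\begin{proof}
Let $\Phi$ be the fixed divisor of $\kappa V$ on $W$. Letting $q\to\infty$ in Lemma~\ref{lem:gauge} gives
\[
\Lambda_0:=\tfrac1T\big(\dv(x_0^{-2n}\partial)+\Phi\big)\le\Lambda\le B_{x_0}.
\]
The divisor $T(-K_W-\Lambda_0)$ is linearly equivalent to the pullback of $\sO_G(1)$, which has bounded degree.
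\end{proof}

Fix a smooth closed point $\xi\in X$. For $\nu\in\R$, let $\sS^{(\nu)}$ be the $\kappa$-span of the forms in $\sR$ that vanish to order at least $\nu$ at $\xi$.

\begin{defn}
Let $\mu$ be a positive integer, and $D$ an integral divisor on $W$ such that $M=-\mu K_W-D$ is ample. Identify $H^0(W,aM)$ with the space of forms $s$ of degree $a\mu$ with $\dv(s)\ge aD$. We say that $(\mu,D)$ is \emph{free of order $\nu$} if $\sS^{(\nu)}\cap H^0(W,M)$ generates $\sO_W(M)$. We call it \emph{free} if it is free of order $0$.
\end{defn}

If $(\mu,D)$ is free, then $D\ge\mu\Lambda$, and so
\begin{equation}
\label{eq:free}
\deg M+\deg(D-\mu\Lambda)=\mu\deg(-K_W-\Lambda)\lesssim\mu/T,
\end{equation}
with both terms on the left nonnegative. Since $W^*\to G^*$ is birational, there is a constant $a$ such that $\kappa V^a$ contains the product of $H^0(W,H)$ with some nonzero form. Thus there is a free pair $(m_0,D_0)$ with $M\sim H$ and $m_0\lesssim T$.

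The next lemma is our only way of producing new sections.

\begin{lem}
\label{lem:lift}
Let $(\mu,D)$ be free of order $\nu\ge0$, and put $M=-\mu K_W-D$. Let $s_j\in\sS^{(\nu_j\deg s_j)}$ be finitely many nonzero forms of positive degree. Let $t_j\ge0$ and $\beta>0$ be rational numbers such that $m=\tau+\sum t_j+\beta\mu-1$ is a positive integer. Set
\[
\Theta=\tau B_g+\sum t_jB_{s_j}+\beta D.
\]
\begin{enumerate}[\quad\rm(1)]
\item If $\beta M-dH$ is ample, then $b_m(E)\le\ord_E\Theta$ for every $E$ over $W$.
\item Let $D'$ be an integral divisor with $M'=-mK_W-D'$ ample, and put $\Gamma=\Theta-D'$. Suppose that $\beta M-\Gamma^--dH$ is ample, and that $\Gamma\le(1-\delta)\Sigma+\eta$ with $\Sigma,\eta,\delta$ as in Lemma~\ref{lem:smooth}~{\rm(2)}. Then $(m,D')$ is free of order $\nu'$ for each $\nu'<\beta\nu+\sum t_j\nu_j-n$. In particular, it is free.
\end{enumerate}
\end{lem}

\begin{proof}
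The index $i$ is fixed in this proof. Let $Q=p^e$ run over the powers of $q$, and put $g_Q=g^{(Q-1)/(q-1)}$. Since $g_{qQ}=gg_Q^q$, induction and Theorem~\ref{thm:cover}~(2) give $g_Q\kappa\subseteq\kappa^Q\sR$. Hence, in the degrees where the trace is defined,
\begin{equation}
\label{eq:stable}
\Tr_Q(g_Q\sS^{(\rho)})\subseteq\sS^{(\rho/Q-n)}\qquad\text{for all }\rho.
\end{equation}

The ring $\bigoplus_aH^0(W,aM)$ is finite over the subalgebra generated by $\sS^{(\nu)}\cap H^0(W,M)$. Every form is a quotient of two forms in $\sS$. So there is a nonzero form $h_0\in\sS$ with $h_0H^0(W,aM)\subseteq\sS^{(a\nu-O(1))}$ for all $a$. Fix a large integer $a_0$, and put
\[
a=\lfloor\beta Q\rfloor-a_0,\qquad h=g_Qh_0h_1\prod_js_j^{\lfloor t_jQ/\deg s_j\rfloor}.
\]
Here $h_1\in\sS$ is a nonzero form such that $\deg h+a\mu=Qm+Q-1$. Its degree is $a_0\mu+O(1)$, so it exists and can be taken from a finite set. Then $\dv(h)+aD=Q\Theta+O(1)$. By \eqref{eq:stable}, we have $\Tr_Q(hH^0(W,aM))\subseteq\sS_m^{(\nu')}$ for $Q\gg0$, with $\nu'$ as in (2).

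(1) For $Q\gg0$, Serre vanishing gives $H^j(W,aM-jQH)=0$ for $1\le j\le d$. So $F^e_*\sO_W(aM)$ is $0$-regular, and is generated by global sections. Hence forms in $\sS_m$ generate the sheaf $\Tr_Q(h\sO_W(aM))$. Trivialize the canonical sheaf at the center of $E$. Let $\psi$ be a generator of $h\sO_W(aM)$ there, and let $J$ be the fractional ideal $\Tr_Q(\psi\sO_W)$. Since $F^e_*\sO_W$ is locally free and the trace generates its dual, we have $\psi\in J^{[Q]}$. Therefore
\[
b_m(E)\le\ord_EJ\le\tfrac1Q\ord_E\psi=\ord_E\Theta+\tfrac1QO(1).
\]

(2) Put $\Gamma_Q=\dv(h)+aD-QD'$, so that $\Gamma_Q^\pm=Q\Gamma^\pm+O(1)$. The rule $s\mapsto\Tr_Q(hs)$ defines a map
\[
F^e_*\sO_W(aM-\Gamma_Q^-)\longrightarrow\sO_W(M').
\]
Locally, it is multiplication by the equation of $\Gamma_Q^+$ followed by a generator of the dual of $F^e_*\sO_W$. By Lemma~\ref{lem:smooth}~(2), it is surjective for $Q\gg0$. Its source is $0$-regular as in (1), hence globally generated.
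\end{proof}

Put $\Pi=(\tau B_g-\tau\Lambda)+(d+1)(D_0-m_0\Lambda)$. This divisor is effective, and has bounded degree by Lemma~\ref{lem:degree} and \eqref{eq:free}.

\begin{lem}
\label{lem:support}
For each integer $m\ge\tau+(d+1)m_0$ and each $E$ over $W$,
\begin{equation}
\label{eq:approx}
mb(E)\le b_m(E)\le mb(E)+\ord_E(\Lambda+\Pi).
\end{equation}
Moreover, $\Lambda$ has bounded support and bounded coefficients.
\end{lem}

\begin{proof}
Put $t=m+1-\tau-(d+1)m_0$, so that $0<t\le m$. Apply Lemma~\ref{lem:lift}~(1) to $(m_0,D_0)$, with $\beta=d+1$ and a single form $s$ of weight $t$. Taking the infimum over $s$ gives
\[
b_m(E)\le tb(E)+(m-t)\ord_E\Lambda+\ord_E(\Lambda+\Pi).
\]
Since $\ord_E\Lambda\le b(E)$, this proves \eqref{eq:approx}.

Let $P$ be a prime divisor on $W$, and put $a_P=1-b(P)\ge\epsilon$. As $b_m(P)$ is an integer, \eqref{eq:approx} shows that the fractional part of $ma_P$ is at most $1-a_P+\ord_P\Pi$ for all large $m$. Suppose that $\ord_P\Pi<a_P/2$. Then these fractional parts are less than $1-a_P/2$. So $a_P$ is rational, and its denominator $r$ satisfies $1-1/r<1-a_P/2$. This forces $a_P=1/r$, so that $b(P)=0$ or $b(P)\ge1/2$.

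For the remaining $P$, we have $\sum a_P\deg P\le2\deg\Pi$. Since $a_P\ge\epsilon$, their total degree is bounded. They include all components of $\Lambda^-$, and $-b(P)<a_P$, so $\deg\Lambda^-$ is bounded. Since $\deg\Lambda\le\deg(-K_W)$, the degree of $\Lambda^+$ is bounded too. Thus the divisors with $b(P)\ge1/2$ also have bounded total degree.
\end{proof}

\begin{prop}
\label{prop:T}
The integer $T$ is bounded.
\end{prop}

\begin{proof}
Suppose not. Then $d>0$. By Lemma~\ref{lem:support}, after passing to a bounded log resolution we may assume that $\Lambda$ is supported on a bounded simple normal crossing divisor $\Sigma$. By \eqref{eq:eps}, we have $\Lambda\le(1-\epsilon)\Sigma$.

Fix a constant integer $r>\deg\Lambda^-+d+1$. Among the free pairs $(\mu,D)$ with $M$ numerically equivalent to $rH$, choose one with $\mu$ minimal. The pair $(rm_0,rD_0)$ shows that $\mu\lesssim T$. By \eqref{eq:free}, we have $T\lesssim\mu$, and $\deg(D-\mu\Lambda)$ is bounded. We shall find such a pair with smaller $\mu$.

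The number of components of $\Sigma$ is bounded. By Dirichlet's approximation theorem, there are an integer $1\le m_1\le\sqrt T$ and an integral divisor $\Lambda_1$ supported on $\Sigma$ such that $\Lambda_1-m_1\Lambda$ has infinitesimal coefficients. Consider the integral divisor
\[
\Xi=m_1K_W+\Lambda_1\sim_\Q(\Lambda_1-m_1\Lambda)-m_1(B_{x_0}-\Lambda).
\]
The right side is a difference of effective divisors of infinitesimal degree. By Lemma~\ref{lem:smooth}~(1), an effective divisor $\eta$ is of the form $(\deg\eta)H-\eta'$ with $\eta'$ nef and $\eta'\le(\deg\eta)H$. It follows that the integers $\Xi\cdot H^{d-1}$ and, if $d\ge2$, $\Xi^2\cdot H^{d-2}$ are infinitesimal. So they vanish, and $\Xi$ is numerically trivial by the Hodge index theorem \cite[Theorem~9.6.3]{Kl}.

Put $\theta=(m_1+\tau-1)/\mu$, which is nonnegative and infinitesimal. We apply Lemma~\ref{lem:lift}~(2) with no forms $s_j$, with $\beta=1-\theta$, and with $D'=D-\Lambda_1$. Then $m=\mu-m_1$ and $M'=M+\Xi$, while
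\[
\Gamma=\tau B_g-\theta D+\Lambda_1=\Lambda+(\tau B_g-\tau\Lambda)-\theta(D-\mu\Lambda)+(\Lambda_1-m_1\Lambda).
\]
Since $\tau/T$ is infinitesimal, $\Gamma-\Lambda$ is a difference of effective divisors of infinitesimal degree. Hence $\Gamma\le(1-\epsilon)\Sigma+\eta$ with $\deg\eta<\epsilon$. Also $\beta M-\Gamma^--dH$ is ample, by Lemma~\ref{lem:smooth}~(1) and the choice of $r$. So $(\mu-m_1,D')$ is free, contradicting the minimality of $\mu$.
\end{proof}

It follows that $m_0$ and $D_0$ are bounded, and that $\tau$ is infinitesimal.

\begin{prop}
\label{prop:klt}
There is a form $\sigma\in\sS$ of bounded positive degree such that $B_\sigma$ is bounded and the sub-pair $(W^*,B_\sigma^*)$ is klt.
\end{prop}

\begin{proof}
We may assume that $d>0$. Choose a bounded very ample effective divisor $L$ with $L\ge-\Lambda$ and $L\ge\Lambda+(d+1)(D_0-m_0\Lambda)$. Let $m$ be a large constant. Then $\sS_m\subseteq H^0(W,-mK_W+mL)$ is a bounded linear system. Take a bounded log resolution of this system and of $L$, and let $E$ be a bounded prime divisor on it.

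The effective divisor $\tau B_g-\tau\Lambda$ has infinitesimal degree. By Lemma~\ref{lem:smooth}~(1), so does its pullback to the resolution, and hence its order along $E$ is infinitesimal. Now \eqref{eq:eps} and \eqref{eq:approx} give
\[
A_W(E)-\tfrac1m\big(b_m(E)-\ord_EL\big)\ge\epsilon
\]
up to an infinitesimal error. Both sides are constants, so the error can be dropped.

Choose a general $\sigma^*\in\sS_m^*$ and a general $L_1^*\in|L^*|$. By Bertini's theorem,
\[
B=B_\sigma^*+\tfrac1m(L_1^*-L^*)
\]
defines an $\epsilon$-lc sub-pair on $W^*$. It satisfies $B\sim_\Q-K_{W^*}$ and $B\ge-2L^*$. Apply Theorem~\ref{thm:lct} over the algebraic closure of $\kappa^*$. It gives $\gamma>0$, independent of $m$, such that $A_{W^*,B}(E)\ge\gamma\ord_EL^*$ for all $E$ over $W^*$. For $m>1/\gamma$, the sub-pair $(W^*,B+\frac1mL^*)$ is therefore klt, and so is $(W^*,B_\sigma^*)$.
\end{proof}

We replace $W$ by a bounded log resolution, so that $B_\sigma$ is supported on a simple normal crossing divisor $\Sigma$ and $B_\sigma\le(1-\delta)\Sigma$ for a constant $0<\delta<1$. By \cite[Proposition~2.36]{KM}, we may also assume that the components of $B_\sigma^+$ are disjoint.

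\begin{prop}
\label{prop:d}
One has $d=n$.
\end{prop}

\begin{proof}
Suppose that $d<n$. By Theorem~\ref{thm:cover}~(3), there is a form $f\in\sR$ with $\nu_1=\ord_\xi(f)/\deg f$ unbounded. Put $t_1=(n+2)/\nu_1$, which is infinitesimal, and $t_2=1-\tau-t_1$. Fix an integer $r>\deg\Lambda^-+d$, and put $(\mu,D)=(rm_0,rD_0)$.

Suppose that $(\mu,D)$ is free of order $\nu$. Apply Lemma~\ref{lem:lift}~(2) with $s_1=f$, $s_2=\sigma$, $\nu_2=0$, $\beta=1$, and $D'=D$. Then $m=\mu$, and $\Gamma=\tau B_g+t_1B_f+t_2B_\sigma$ satisfies
\[
\Lambda\le\Gamma\le B_\sigma+(\tau B_g-\tau\Lambda)+t_1(B_f-\Lambda).
\]
The last two terms are effective of infinitesimal degree, so the hypotheses hold. Hence $(\mu,D)$ is free of order $\nu+1$. By induction it is free of every order. But $\sR_\mu$ is finite-dimensional, so $\sS_\mu^{(\nu)}=0$ for $\nu\gg0$.
\end{proof}

\begin{thm}
\label{thm:bounded}
The variety $X$ is bounded, and arises from a variety $X^*$ of Fano type.
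\end{thm}

\begin{proof}
By Proposition~\ref{prop:d}, we have $\kappa=k$, and $W$ is birational to $X$. Since the components of $B_\sigma^+$ are disjoint, every divisor $E$ exceptional over $W$ has $A_\sigma(E)>1$. Every prime divisor on $X$ has $A_\sigma(E)\le1$. So $W\dashrightarrow X$ is a birational contraction. It contracts the bounded divisor $\Xi=\lceil\Lambda^-\rceil$, because the forms in $\sR$ have no poles on $X$. Note that $B_\sigma^-\le\Xi$.

The divisor $B_\sigma+\Xi\sim_\Q-K_W+\Xi$ is big on $W^*$, since $H^0(W,T'(-K_W+\Xi))$ contains $V$. So, for a small rational constant $\gamma>0$, the boundary $\Delta_0=B_\sigma^++\gamma\Xi$ is big and klt on $W^*$. We have
\[
K_W+\Delta_0\sim_\Q B_\sigma^-+\gamma\Xi.
\]
The right side is effective, has support $\Supp\Xi$, and is exceptional over $X$. Each of its integral multiples has a one-dimensional space of sections on $W$, hence on $W^*$.

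By \cite{BCHM}, the pair $(W^*,\Delta_0^*)$ has a log terminal model $Y^*$ on which the log canonical divisor is semiample. That divisor has Iitaka dimension zero, so it is $\Q$-linearly trivial, and $W^*\dashrightarrow Y^*$ contracts exactly the components of $\Xi^*$. The boundary is big, so $Y^*$ is of Fano type. Finally, $Y\dashrightarrow X$ is a birational contraction, and Lemma~\ref{lem:transfer}~(1) applies.
\end{proof}

We now leave the ultraproduct notation.

\begin{cor}
\label{cor:main}
There is an integer $N=N(n,\epsilon)$ such that assertions {\rm(1)--(4)} of Theorem~A hold for every potentially $\epsilon$-Fano variety of dimension $n$ and characteristic $p>N$. In particular, Theorem~A holds.
\end{cor}

\begin{proof}
If not, then for each $i$ there is such a variety of characteristic greater than $i$ for which one of the assertions fails with $N=i$. Apply the results above to this sequence. Theorem~\ref{thm:bounded} gives the embedding in (1), and Lemma~\ref{lem:gauge} gives $\vol(-K_X)\le\deg G$. Assertion (2) holds with $m=T'\deg\sigma$ and $D=\dv(\sigma^{T'})$. Lemma~\ref{lem:transfer}~(2) gives (3) and (4). This is a contradiction. Theorem~A follows by Lemma~\ref{lem:basic}~(1).
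\end{proof}

\begin{cor}
\label{cor:graded}
Theorem~B holds.
\end{cor}

\begin{proof}
Put $X=\Proj R$ and $L=\sO_X(1)$. As $R$ is normal, it is the section ring of $L$.

(1) A section ring of a globally $F$-regular variety is strongly $F$-regular \cite[Proposition~5.3]{SS}. The anti-canonical cover is $\bigoplus_{j\ge0}\bigoplus_{m\in\Z}H^0(X,mL-jK_X)$. This is a quotient of the ring in Theorem~A~(4) for the divisors $L$, $-L$, and $-K_X$.

(2) The punctured cone is a $\mathbb G_m$-bundle over $X$, so $X$ is $\epsilon$-lc. Moreover $-K_X\sim_\Q tL$, where $t>0$ is the log discrepancy of the exceptional divisor of the blow-up of $\m$. Thus (1) applies, and $\lct(\m)\le t$. For divisible $r$, the module $\omega_R^{(r)}$ is free on a generator of degree $rt$, so $\fpt(\m)=t$ by \cite[Proposition~4.5]{STV}. Since $F$-pure pairs are log canonical \cite{HW,Ta}, we also have $\fpt(\m)\le\lct(\m)$. Hence the thresholds agree. The ring $R$ is Cohen--Macaulay, and the Gorenstein criterion follows from \cite[Theorem~A]{STV}.
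\end{proof}

\section{Characteristic zero case}
\label{sec:zero}

In this section $k$ has characteristic zero. We prove the bound used in Proposition~\ref{prop:klt}.

\begin{thm}
\label{thm:lct}
Let $W$ be a smooth projective variety over $k$, let $L$ be an effective integral divisor on $W$, and let $\epsilon>0$. There is $\gamma>0$ such that
\[
A_{W,B}(E)\ge\gamma\ord_EL
\]
for every $\epsilon$-lc sub-pair $(W,B)$ with $B\sim_\Q-K_W$ and $B\ge-L$, and every prime divisor $E$ over $W$.
\end{thm}

We push the log discrepancy down a tower of projective lines. Towers of curves appear in a related problem in \cite{Bi3}, and the slope estimate below is of the kind used on surfaces in \cite{FJ}. The additional point is that the pushforward is governed by a difference of two nef divisors of bounded degree.

By a \emph{valuation} we mean a positive rational multiple of some $\ord_E$. Log discrepancies are extended to valuations by homogeneity. The log discrepancy of $\ord_E$ with respect to a rational top form $s$ is $1+\ord_Es$. In characteristic zero, it is unchanged when the valuation is extended to a finite field extension.

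Fix a nonconstant $y_1\in k(W)$, and complete it to a transcendence basis $y_1,\dots,y_d$. Put $K_j=k(y_1,\dots,y_j)$ and $Z_j=(\PP^1)^j$. We may assume that $W\to Z_d$ is a morphism, after replacing $W$ by a fixed higher model, $B$ by its crepant pullback, and $L$ by a larger divisor. For $B$ as in the theorem and a valuation $v$ of $K_j$, put
\[
\Psi_j(v)=\min\{A_{W,B}(w)\mid w\text{ is a valuation of }k(W)\text{ extending }v\}.
\]
The minimum is attained on a log resolution. Let $A_j(v)$ be the log discrepancy with respect to $dy=dy_1\wedge\dots\wedge dy_j$.

\begin{lem}
\label{lem:nef}
There is a number $C$, independent of $B$, with the following property. For $2\le j\le d$ and each finite set of valuations of $K_j$, there are $\varphi\in K_j^\times$ and $l>0$ such that
\[
\Psi_j(v)=A_j(v)+v(\varphi)/l
\]
on this set, and $\varphi$ has degree at most $Cl$ as a rational function of $y_j$ over $K_{j-1}$.
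\end{lem}

\begin{proof}
Write $Z=Z_j$ and $\pi\colon W\to Z$. Choose a rational $m$-canonical form with divisor $-mB$, and let $s$ be an $m$-th root of it. Let $Y\to W$ be a smooth projective model of the cyclic extension defined by $s$. Since $(W,B)$ is klt, $s$ is a regular top form on $Y$. The Galois group acts on $s$ by a character $\chi$, and the $\chi$-eigenforms are the products $hs$ with $h\in k(W)$.

Given a generically finite morphism $Z'\to Z$ from a smooth projective variety, let $f'\colon Y'\to Z'$ be a resolution of the dominant components of $Y\times_ZZ'$. Choose $Z'$ so that each component of $Y'$ has connected fibers, and $f'$ is smooth off a simple normal crossing divisor, with unipotent local monodromy. Then $f'_*\omega_{Y'/Z'}$ is locally free and nef \cite[Theorem~5]{Ka}. It is the canonical extension of the Hodge bundle \cite[Theorem~2.6]{Ko}, so it commutes with further base changes of this kind. Let $\sV$ be its $\chi$-summand. After blowing up $Z'$, we may assume that the rational section $s/dy$ spans a subbundle $\sO(S)\subseteq\sV$, where $S$ is its divisor.

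We claim that, for every extension $v'$ of $v$ to $k(Z')$,
\begin{equation}
\label{eq:S}
\Psi_j(v)=A_j(v)+v'(S).
\end{equation}
After a further base change and rescaling, we may assume that $v'=\ord_P$ for a prime divisor $P\subset Z'$, and that $f'$ is semistable over the generic point of $P$. The relative form $s/dy$ has no horizontal poles. So the minimum defining $\Psi_j(v)$ is attained on a component of the fiber over $P$. It equals $A_j(v)$ plus the least order of $s/dy$ along these components, and this least order is $\ord_PS$.

Next we bound degrees. Let $\ell$ be the generic fiber of $Z_j\to Z_{j-1}$. Let $\ell'$ be its preimage in $Z'$, and let $e$ be the degree of the finite flat map $\rho\colon\ell'\to\ell$. The vector bundle $\sG=(\pi_*\sO_W(L)\otimes\omega_Z^{-1})|_\ell$ and its rational section $s_0=1/dy$ do not depend on $B$. Let $\sG_0$ be the line subbundle spanned by $s_0$.

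If $hs$ is regular over an open subset of $W$, then $\dv(h)\ge\lfloor B\rfloor\ge-L$ there. Under a flat base change followed by a resolution, the direct image of the relative canonical sheaf can only become smaller \cite[Lemma~3.2]{Vi}. Thus division by $s$ gives an inclusion $\sV|_{\ell'}\subseteq\rho^*\sG$ that takes $s/dy$ to $s_0$. Hence $S|_{\ell'}\le\rho^*\dv(s_0)$, and $(\sV/\sO(S))|_{\ell'}$ embeds in $\rho^*(\sG/\sG_0)$. Put $S_1=\det\sV$ and $S_2=\det(\sV/\sO(S))$. These classes are nef, $S\sim S_1-S_2$, and
\[
\deg_{\ell'}S^+\le C'e,\qquad\deg_{\ell'}S_2\le C'e,
\]
with $C'$ independent of $B$.

Choose an ample $\Q$-divisor $A$ on $Z'$ with $\deg_{\ell'}A\le e$. For divisible $r$, choose $D_1\in|r(S_1+A)|$ and $D_2\in|r(S_2+A)|$ containing no center of an extension of the given valuations. Let $\psi$ be a function with divisor $rS-D_1+D_2$, and let $\varphi\in K_j$ be its norm. By \eqref{eq:S}, the required identity holds with $l=er$. The number of zeros of $\varphi$ on $\ell$ is at most $\deg_{\ell'}(rS^++D_2)\le(2C'+1)l$.
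\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lct}]
We show by descending induction that there are $\epsilon_j>0$, independent of $B$, such that $\Psi_j(v)\ge\epsilon_j$ for every $\Z$-valued valuation $v$ of $K_j$. The case $j=1$ gives $A_{W,B}(E)\ge\epsilon_1\ord_E(y_1)$ for all $E$. Applying this to finitely many local equations $y_1$ of the original divisor $L$ proves the theorem.

For $j=d$, take $\epsilon_d=\epsilon/[k(W):K_d]$. Suppose that $\epsilon_j$ has been found, with $j\ge2$. Let $w$ be a $\Z$-valued valuation of $K_{j-1}$, and let $\widehat K$ be the completion. For $\alpha$ algebraic over $\widehat K$ and $\rho\in\Q$, put
\[
v_{\alpha,\rho}\Big(\sum_ha_h(y_j-\alpha)^h\Big)=\min_h\{w(a_h)+h\rho\}.
\]
The valuations of $K_j$ extending $w$ are exactly the restrictions of the $v_{\alpha,\rho}$, and
\[
A_j(v_{\alpha,\rho})=A_{j-1}(w)+\rho.
\]
The valuation $v_{\alpha,\rho}$ depends only on the disc $D(\alpha,\rho)=\{\beta\mid w(\beta-\alpha)\ge\rho\}$. For $\varphi\in K_j^\times$, the function $\rho\mapsto v_{\alpha,\rho}(\varphi)$ is piecewise linear. Its slope is the number of zeros minus the number of poles of $\varphi$ in the disc.

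Choose $\alpha$ and $\rho$ with $\Psi_j(v_{\alpha,\rho})=\Psi_{j-1}(w)$, and let $r$ be the number of conjugates of $D(\alpha,\rho)$ over $\widehat K$. For $\rho'<\rho$ close to $\rho$, the disc $D(\alpha,\rho')$ also has $r$ disjoint conjugates. A function of degree at most $Cl$ therefore has at most $Cl/r$ zeros, and at most $Cl/r$ poles, in this disc. By minimality and Lemma~\ref{lem:nef},
\[
0\le\Psi_j(v_{\alpha,\rho'})-\Psi_j(v_{\alpha,\rho})\le(C/r-1)(\rho-\rho').
\]
Hence $r\le C$.

The stabilizer of $D(\alpha,\rho)$ fixes an extension of $\widehat K$ of degree $r$. The average of the conjugates of $\alpha$ over this extension lies in the disc, since the residue characteristic is zero. Replace $\alpha$ by this average. Then $w$ takes values in $\frac1r\Z$ on $\widehat K(\alpha)$.

Put $Q=\lceil2(1+C)/\epsilon_j\rceil$. By Dirichlet's theorem, there are integers $a$ and $b$ with $1\le a\le Q$ and $|ar\rho-b|\le1/Q$. Put $\rho''=b/(ar)$. The valuation $ar\,v_{\alpha,\rho''}$ is $\Z$-valued. Using Lemma~\ref{lem:nef} once more, we obtain
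\[
\epsilon_j\le ar\,\Psi_j(v_{\alpha,\rho''})\le ar\,\Psi_{j-1}(w)+(1+C)\,ar\,|\rho-\rho''|\le QC\,\Psi_{j-1}(w)+\epsilon_j/2.
\]
So we may take $\epsilon_{j-1}=\epsilon_j/(2QC)$.
\end{proof}

We close with a criterion for being of Fano type. Schwede and Smith \cite{SS} asked whether varieties of globally $F$-regular type are of Fano type. Ajit and Apsley \cite{AA} proved this when the $F$-signatures of the reductions of a cone are bounded away from zero. We do not settle the question, but a uniform bound on discrepancies also suffices, with no hypothesis on Frobenius.

\begin{cor}
Let $X$ be a normal projective variety over $k$, with a model over a finitely generated $\Z$-algebra $\sA\subset k$. Then $X$ is of Fano type if and only if, for some $\epsilon>0$, the geometric fibers over a dense set of closed points of $\Spec\sA$ are potentially $\epsilon$-Fano.
\end{cor}

\begin{proof}
If $X$ is of Fano type, spread out a log resolution of a klt log Fano pair and use Lemma~\ref{lem:basic}~(1). Conversely, since $\sA$ is countable, we can choose a sequence in the dense set that eventually lies in every nonempty open subset of $\Spec\sA$. Then $\sA$ embeds in the ultraproduct $\Omega$ of the algebraic closures of the residue fields. By Corollary~\ref{cor:main}, there is a constant $m$ for which assertion (2) of Theorem~A holds on these fibers. Passing to the ultraproduct, we see that $-K_{X_\Omega}$ is big, and that $(X_\Omega,\frac1mD)$ is klt for some $D\in|-mK_{X_\Omega}|$. So $X_\Omega$ is of Fano type. This property does not depend on the algebraically closed ground field.
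\end{proof}

\end{document}
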